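\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\del\partial
\newcommand\RR{\mathbb R}
\newcommand\eps\epsilon
\newcommand\sgn{\operatorname{sgn}}
\newcommand\Ecal{\mathcal E}
\newcommand\Hcal{\mathcal H}
\newcommand\Bcal{\mathcal B}
\newcommand\Mdot{\dot{\mathcal M}}

\begin{document}

\title{\bf\Large The Michel flow is a global attractor for weakly regular fluids\\ on a Schwarzschild background}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the late-time behavior of spherically symmetric isothermal fluids outside a Schwarzschild black hole. We prove that every entropy solution which is initially at a finite distance, in an energy norm, from Michel's transonic accretion flow converges to this flow, locally in space and up to the horizon. The data may be arbitrarily large, and shocks and vacuum regions are allowed. For this model, the dynamics therefore selects the equilibrium with maximal accretion rate, as Bondi predicted. The proof rests on a family of monotone functionals, which also yields Lyapunov stability and an integrated local decay estimate. Our condition at the horizon is sharp up to a logarithmic divergence, and every other equilibrium with the same state at infinity is destroyed by changing it in an arbitrarily thin layer around the horizon. Finally, we treat a gas that is initially homogeneous and at rest. Its distance to the Michel flow is infinite, and we prove convergence in time average with an explicit rate.
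\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the long-time dynamics of a compressible fluid surrounding a Schwarzschild black hole. If the fluid is at rest at infinity with a given density $\rho_\infty>0$, the steady state equations do not determine the rate at which it is accreted: there is a continuum of equilibria, some of which contain a standing shock. Bondi \cite{Bondi}, in the Newtonian setting, argued that the one realized in nature should be the transonic flow, whose accretion rate is maximal. Its relativistic counterpart was found by Michel \cite{Michel}. Our main result is that the Michel flow is indeed selected by the evolution, however large the initial data are and whatever shocks form.

We normalize the light speed to $1$. The exterior of a black hole of mass $M>0$ carries the metric
\begin{equation}\label{metric}
g=-N^2dt^2+N^{-2}dr^2+r^2g_{S^2},\qquad N:=\Big(1-\frac{2M}r\Big)^{1/2},\qquad r>2M.
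\end{equation}
A perfect fluid with mass-energy density $\rho$, unit velocity $u$ and pressure $p$ obeys the Euler equations $\nabla_\alpha\big((\rho+p)u^\alpha u^\beta+pg^{\alpha\beta}\big)=0$. We work with the model of LeFloch and Xiang \cite{LX}: the flow is spherically symmetric and isothermal, that is, $p=k^2\rho$ with a sound speed $k\in(0,1)$. The value $k^2=1/3$ describes radiation. In terms of the velocity $v\in(-1,1)$ measured by static observers, the equations are
\begin{equation}\label{Euler}
\begin{aligned}
&\del_t\Big(r^2\frac{1+k^2v^2}{1-v^2}\rho\Big)+\del_r\Big(r^2N^2\frac{1+k^2}{1-v^2}\rho v\Big)=0,\\
&\del_t\Big(r^2N^2\frac{1+k^2}{1-v^2}\rho v\Big)+\del_r\Big(r^2N^4\frac{v^2+k^2}{1-v^2}\rho\Big)
=MN^2\frac{3v^2+3k^2-1-k^2v^2}{1-v^2}\rho+2k^2rN^4\rho .
\end{aligned}
\end{equation}
No boundary condition is imposed. Let $d(t,r)$ be the distance between the fluid state and the Michel state, measured in the variables $\sqrt\rho\,u^\alpha$ and $\sqrt\rho$ (see \eqref{distance}). We prove that \emph{every} entropy solution of \eqref{Euler} satisfies
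\begin{equation}\label{intro-est}
\sup_{t\ge0}\int_{2M}^\infty d^2\,r^2dr+\int_0^\infty\!\!\int_{2M}^\infty\frac{N^2}{r^5}\,d^2\,drdt
\le C(k,M)\int_{2M}^\infty d(0,r)^2\,r^2dr .
\end{equation}
Whenever the right-hand side is finite, we also prove that $d(t,\cdot)\to0$ in $L^2(2M,R)$ for every $R$. No bound on the amplitude or on the total variation of the solution is assumed.

The paper is organized as follows. In Section~\ref{sec:2}, we rewrite \eqref{Euler} along null directions and define entropy solutions. Section~\ref{sec:3} collects what we need about equilibria. These are classical, and we refer to \cite{BDE,CS,LX}. The linear stability of the Michel flow was established by Moncrief \cite{Moncrief}; see also \cite{Garlick,CMS}. Its selection by the nonlinear evolution has been investigated by formal and numerical methods \cite{RB,MM,Keto}. LeFloch and Xiang \cite{LX} constructed global weak solutions to \eqref{Euler} with large data, but their total variation bound grows exponentially in time, and the asymptotic behavior was left open. On numerical grounds, they later conjectured that compactly perturbed equilibria return to equilibrium \cite[Conjecture 1.3]{LX2}. Late-time results are available for the simpler Burgers model on this background \cite{LX2,BL}. For the related problem of transonic flows in nozzles, see Liu \cite{Liu} and Ohnawa and Suzuki \cite{OS}. We are not aware of an earlier convergence theorem for large solutions of \eqref{Euler} with $\rho_\infty>0$.

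Section~\ref{sec:4} contains the heart of the argument. We use the relative entropy method of Dafermos \cite{Daf79} and DiPerna \cite{DiPerna}. The associated current is known in relativistic thermodynamics as the information current \cite{GAH}. It is well known that this method produces a favorable sign around a planar rarefaction wave; see \cite{FK} and, for relativistic fluids, \cite{ChenLi}. Our first observation is that the Michel flow has the same property, although it compresses the fluid. Indeed, a linear pressure law lets us absorb the area of the spheres into the density, and what remains is a one-dimensional flow whose velocity increases with $r$. The resulting dissipation controls the velocity only. Our second observation is that, if $w$ denotes the infall speed of the Michel flow, the weight $1-w^2$ turns the dissipation into a sum of squares which also controls the density. Every nonnegative, nondecreasing, concave function of $1-w^2$ then provides a monotone functional.

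In Section~\ref{sec:5}, we prove the main result, Theorem~\ref{main}. The estimate \eqref{intro-est} is a fully nonlinear analogue of the integrated decay estimates for waves \cite{Morawetz,DR}. For compact perturbations of the Michel flow, the theorem gives an asymptotic form of the conjecture in \cite{LX2} and shows that the limit is the original equilibrium. We also show that the other equilibria are unstable and that our hypothesis at the horizon is essentially optimal. Section~\ref{sec:6} deals with a gas that is initially homogeneous and at rest, for which the right-hand side of \eqref{intro-est} is infinite. Section~\ref{sec:7} discusses other backgrounds and the limits of the method.

Unless stated otherwise, the constants implied by $\lesssim$ and $\simeq$ depend on $k$ and $M$ only.

\section{The Euler equations in null form}\label{sec:2}

\subsection*{Reduction to a flow in a potential}

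We use the coordinate $x:=r+2M\ln(r/2M-1)\in\RR$, for which $\del_x=N^2\del_r$. A prime always denotes $d/dx$, and we set $L_\pm:=\del_t\pm\del_x$. The {\bf rapidity} $\chi$, the {\bf weighted density} $\sigma$ and the {\bf potential} $\Phi$ are defined by
\[
v=\tanh\chi,\qquad \sigma:=r^2N^2\rho,\qquad \Phi:=2k^2\ln r-(1-k^2)\ln N .
\]
We have
\begin{equation}\label{Phi}
\Phi'=\frac{2k^2(r-r_*)}{r^2},\qquad r_*:=\frac{1+3k^2}{2k^2}M>2M .
\end{equation}
As in \cite{LX}, we write $\kappa:=(1-k^2)/(1+k^2)\in(0,1)$, so that $1+\kappa=2/(1+k^2)$ and $1-\kappa=k^2(1+\kappa)$.

\begin{lemma}[Null form of the Euler equations]
The system \eqref{Euler} is equivalent to
\begin{equation}\label{null}
L_\pm\big(\sigma e^{\pm2\chi}\big)+\kappa L_\mp\sigma=\pm(1+\kappa)\Phi'\sigma .
\end{equation}
\end{lemma}

\begin{proof}
Multiply the first equation in \eqref{Euler} by $N^2$. In the second one, use $\del_r(N^2F)=\del_xF+2MF/r^2$. After multiplication by $1+\kappa$, we obtain
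\begin{equation}\label{balance}
\begin{aligned}
&\del_t\big(\sigma(\cosh2\chi+\kappa)\big)+\del_x\big(\sigma\sinh2\chi\big)=0,\\
&\del_t\big(\sigma\sinh2\chi\big)+\del_x\big(\sigma(\cosh2\chi-\kappa)\big)=(1+\kappa)\Phi'\sigma .
\end{aligned}
\end{equation}
The sum and the difference of these equations give \eqref{null}.
\end{proof}

\subsection*{Entropy solutions}

The entropy density of the fluid is $\rho^{1/(1+k^2)}$. With
\[
S:=r^2N\rho^{1/(1+k^2)}=\big(e^\Phi\sigma\big)^{1/(1+k^2)},
\]
the second law of thermodynamics $\nabla_\alpha(\rho^{1/(1+k^2)}u^\alpha)\ge0$ becomes
\begin{equation}\label{entropy}
L_+\big(Se^\chi\big)+L_-\big(Se^{-\chi}\big)\ge0 .
\end{equation}

\begin{definition}
Let $\rho_0\ge0$ and $|v_0|<1$ satisfy $\rho_0/(1-v_0^2)\in L^1_{\rm loc}(\RR)$. A measurable pair $\rho\ge0$, $|v|<1$ is an {\bf entropy solution} with data $(\rho_0,v_0)$ if $\rho/(1-v^2)\in L^1_{\rm loc}([0,\infty)\times\RR)$, and \eqref{null} and \eqref{entropy} hold in the sense of distributions on $[0,\infty)\times\RR$, the initial terms being given by $(\rho_0,v_0)$.
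\end{definition}

The functions $\sigma$, $\sigma e^{\pm2\chi}$ and $Se^{\pm\chi}$ are then locally integrable. We call {\bf regular times} the time $t=0$ and the common Lebesgue points of these five functions, regarded as maps from $(0,\infty)$ to $L^1_{\rm loc}(\RR)$. Almost every time is regular. \emph{Throughout, statements about the solution at a given time, including limits and suprema in $t$, refer to regular times.}

Suppose that $\del_t\eta+\del_x\psi\le H$ is obtained by combining \eqref{null} and \eqref{entropy} with smooth multipliers. Then, for $t_1<t_2$ and every compactly supported Lipschitz function $\theta\ge0$,
\begin{equation}\label{integrated}
\int_\RR\eta\theta\,dx\,\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int_\RR\big(\eta\,\del_t\theta+\psi\,\del_x\theta+H\theta\big)\,dxdt .
\end{equation}
We will use the {\bf causal cutoffs}
\begin{equation}\label{cutoff}
\theta_\Lambda(t,x):=\min\big(1,(\Lambda-t-|x|)_+\big).
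\end{equation}
If $|\psi|\le\eta$, they satisfy $\eta\,\del_t\theta_\Lambda+\psi\,\del_x\theta_\Lambda\le0$.

\subsection*{Shock waves}

For $v\in(0,1)$, let $f(v):=v^{k^2}(1-v^2)^{(1-k^2)/2}$. Direct calculations give
\begin{equation}\label{f}
\frac{d\ln f}{d\ln v}=\frac{k^2-v^2}{1-v^2},\qquad
|S\sinh\chi|^{1+k^2}=e^\Phi f(|v|)\,\frac{\sigma|v|}{1-v^2}.
\end{equation}

\begin{lemma}[Lax shocks produce entropy]\label{shock}
A stationary discontinuity with distinct velocities $v_L,v_R>0$ satisfies the jump relations if and only if $v_Lv_R=k^2$ and $\sigma v/(1-v^2)$ is continuous. It is a Lax shock if and only if, in addition, $v_L>k$. Every Lax shock, stationary or not, satisfies \eqref{entropy}.
\end{lemma}

\begin{proof}
The jump relations express the continuity of $\sigma v/(1-v^2)$ and of $\sigma(v^2+k^2)/(1-v^2)$, whose ratio is $v+k^2/v$. The characteristic speeds are $(v\pm k)/(1\pm kv)$. The first two claims follow.

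The jump relations and the entropy condition at a discontinuity are invariant under reflections and Lorentz boosts of the $(t,x)$-plane, so it suffices to treat the stationary shock just described. By \eqref{f}, we must show that $f(v_R)\ge f(v_L)$. The function $\ln f(k^2/v_L)-\ln f(v_L)$ vanishes at $v_L=k$, and its derivative with respect to $\ln v_L$ is
\[
\frac{v_L^2-k^2}{1-v_L^2}-\frac{k^2}{v_L^2}\,\frac{v_L^2-k^2}{1-v_R^2}>0. \qedhere
\]
\end{proof}

\section{Fluid equilibria and the Michel flow}\label{sec:3}

\subsection*{Steady state solutions}

We write $\Theta:=(1-v^2)/N^2$.

\begin{lemma}\label{steady}
A smooth pair $(\rho,v)(r)$ with $\rho>0$ solves \eqref{Euler} on an interval if and only if, for some constants $\mu\ge0$ and $\rho_\infty>0$,
\begin{equation}\label{steady-eq}
r^2|v|\,\Theta^{\frac{1-k^2}{2k^2}}=\mu,\qquad \rho=\rho_\infty\Theta^{\frac{1+k^2}{2k^2}} .
\end{equation}
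In this case,
\begin{equation}\label{fluxes}
\frac{\sigma|v|}{1-v^2}=\rho_\infty\mu,\qquad |S\sinh\chi|=\rho_\infty^{1/(1+k^2)}\mu .
\end{equation}
\end{lemma}

\begin{proof}
The first equation in \eqref{balance} says that $\sigma v/(1-v^2)$ is constant. If this constant is zero, the second equation reads $k^2\sigma'=\Phi'\sigma$, which is \eqref{steady-eq} with $\mu=0$. Otherwise, it reads $(v+k^2/v)'=\Phi'(1-v^2)/v$, that is,
\begin{equation}\label{ODE}
\frac{k^2-v^2}{1-v^2}\,\frac{v'}v+\Phi'=0 .
\end{equation}
By \eqref{f}, this means that $f(|v|)e^\Phi$ is a constant $\mu^{k^2}$, which is the first relation in \eqref{steady-eq}. Given this relation, the second one is equivalent to the first identity in \eqref{fluxes}. The second identity in \eqref{fluxes} follows from \eqref{f}.
\end{proof}

A smooth equilibrium defined at $r_*$ satisfies $\mu^{k^2}\le f(k)e^{\Phi(r_*)}$, with equality when $|v(r_*)|=k$. In that case $\Theta(r_*)=1+3k^2$, so the largest possible value of $\mu$ is
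\[
\mu_*:=\frac{M^2}{4k^3}\,(1+3k^2)^{\frac{1+3k^2}{2k^2}} .
\]

\begin{proposition}[The transonic accretion flow]\label{Michel}
For each $\rho_\infty>0$, there is a smooth equilibrium $(\bar\rho,\bar v)$ on $(2M,\infty)$, called the {\bf Michel flow}, which satisfies \eqref{steady-eq} with $\mu=\mu_*$, and whose infall speed $w:=-\bar v$ decreases from $1$ to $0$. On $(2M,\infty)$, one has
\begin{equation}\label{w}
w\simeq r^{-2},\qquad 1-w\simeq N^2,\qquad -w'\simeq N^2r^{-3},\qquad \bar\rho\simeq\rho_\infty .
\end{equation}
As $r\to\infty$,
\begin{equation}\label{w-far}
-\frac{w'}w=\frac2r+O(r^{-2}),\qquad \sqrt{\bar\rho/\rho_\infty}=1+\frac{b_*}r+O(r^{-2}),\qquad b_*:=\frac{1+k^2}{2k^2}M .
\end{equation}
\end{proposition}

\begin{proof}
The functions $-\ln f$ on $(0,1)$ and $\Phi$ on $\RR$ tend to $+\infty$ at both ends. Each has a single critical point, which is a nondegenerate minimum. Hence the two sides of
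\[
\sgn(k-w)\sqrt{\ln f(k)-\ln f(w)}=\sgn(r-r_*)\sqrt{\Phi-\Phi(r_*)}
\]
are diffeomorphisms onto $\RR$, decreasing in $w$ and increasing in $x$ respectively. This equation defines a smooth function $w$ with $w'<0$ and $f(w)e^\Phi=\mu_*^{k^2}$, and we define $\bar\rho$ by \eqref{steady-eq}.

At infinity, $w\to0$ and $\Theta\to1$. At the horizon, $w\to1$, and \eqref{steady-eq} shows that $\Theta$ has a positive limit. Thus $\Theta\simeq1$. The estimates now follow from \eqref{steady-eq} and \eqref{ODE}, the latter giving $-w'/w=\Phi'(1-w^2)/(k^2-w^2)$ for $r\ne r_*$.
\end{proof}

The {\bf accretion rate} of a flow, and its value for the Michel flow (cf.~\cite{BDE}), are
\[
\Mdot(t,r):=-4\pi(1+k^2)\,r^2N^2\frac{\rho v}{1-v^2},\qquad \Mdot_*:=4\pi(1+k^2)\,\mu_*\rho_\infty .
\]

\subsection*{Distance to the Michel flow}

We describe a fluid state by the vector
\[
W=(W_+,W_0,W_-):=\sqrt\rho\,\big(e^\chi,1,e^{-\chi}\big),\qquad |W|_r^2:=W_+^2+W_0^2+N^2W_-^2 .
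\]
The factor $N^2$ accounts for the fact that infalling matter reaches the light speed at the horizon. With bars referring to the Michel flow, we define
\begin{equation}\label{distance}
d(t,r):=|W(t,r)-\overline W(r)|_r,\qquad \Ecal(t):=\int_{2M}^\infty d(t,r)^2\,r^2dr .
\end{equation}
To make the condition $\Ecal(0)<\infty$ explicit, we introduce the {\bf horizon condition}
\begin{equation}\label{H}\tag{H}
\int_{2M}^{3M}\rho_0\Big(\frac1{1-v_0}+\frac{N^2}{1+v_0}\Big)\,dr<\infty
\end{equation}
and, for $b\in\RR$, the {\bf far-field condition}
\begin{equation}\label{F}\tag{F$_b$}
\int_{3M}^\infty\bigg(\Big|\sqrt{\rho_0/\rho_\infty}-1-\frac br\Big|^2+\frac{\rho_0}{\rho_\infty}\,\frac{v_0^2}{1-v_0^2}\bigg)\,r^2dr<\infty .
\end{equation}
Condition \eqref{H} holds, for instance, when the energy $\int_{2M}^{3M}\rho_0(1-v_0^2)^{-1}dr$ is finite. It also holds for the Michel flow.

\begin{lemma}\label{finite}
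Condition \eqref{F} holds if and only if $\rho_\infty^{-1/2}W(0,\cdot)-(1+b/r)(1,1,1)$ belongs to $L^2((3M,\infty);r^2dr)$. Moreover, $\Ecal(0)<\infty$ if and only if \eqref{H} and \eqref{F} hold with $b=b_*$.
\end{lemma}

\begin{proof}
The first claim follows from $|W_+-W_0|+|W_--W_0|=2\sqrt\rho\,|\sinh\chi|$. For the second one, note that $|W|_r^2\simeq\rho/(1-v)+N^2\rho/(1+v)$, and that this quantity is bounded for the Michel flow by \eqref{w}. At infinity, $\rho_\infty^{-1/2}\overline W=(1+b_*/r)(1,1,1)+O(r^{-2})$, and $r^{-2}$ belongs to $L^2((3M,\infty);r^2dr)$.
\end{proof}

\section{A family of monotone functionals}\label{sec:4}

The equations and the entropy inequality are invariant when $\rho$ is multiplied by a positive constant. In this section, and in the proofs of Theorems~\ref{main} and~\ref{slow}, we therefore take $\rho_\infty=1$.

\subsection*{The relative entropy inequality}

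Let $(\hat\rho,\hat\chi)(t,x)$ be a smooth {\bf comparison flow} with $\hat\rho>0$. It need not solve the Euler equations. Given an entropy solution, we set $y:=\sqrt{\rho/\hat\rho}$, $\omega:=\chi-\hat\chi$, and
\begin{equation}\label{J}
P_\pm:=ye^{\pm\omega}-y^\kappa,\qquad G(y):=\kappa y^2+1-\kappa-y^{2\kappa},\qquad J_\pm:=P_\pm^2+G(y).
\end{equation}
Observe that $y=W_0/\widehat W_0$ and $ye^{\pm\omega}=W_\pm/\widehat W_\pm$.

\begin{lemma}\label{equiv}
For all $y\ge0$ and $\omega\in\RR$, one has $G(y)\simeq(y-1)^2$ and $J_\pm\simeq(ye^{\pm\omega}-1)^2+(y-1)^2$.
\end{lemma}

\begin{proof}
By the strict concavity of $z\mapsto z^\kappa$, we have $G(y)>0$ for $y\ne1$. The ratio $G(y)/(y-1)^2$ has the positive limits $1-\kappa$, $2\kappa(1-\kappa)$ and $\kappa$ at $y=0$, $1$ and $\infty$. This proves the first claim. The second one follows, since $|y^\kappa-1|\le|y-1|$.
\end{proof}

To the comparison flow, we associate the smooth functions
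\[
g_\pm:=\widehat Se^{\pm\hat\chi},\qquad h:=\ln(\widehat S/\hat\sigma),\qquad X_\pm:=g_\pm L_\pm(h\mp\hat\chi),\qquad Y:=L_+g_++L_-g_- .
\]

\begin{proposition}[Relative entropy inequality]\label{rel}
Every entropy solution satisfies, in the sense of distributions and including the initial terms,
\begin{equation}\label{rel-eq}
\sum_\pm L_\pm(g_\pm J_\pm)\le\frac{X_++X_-}2\,(P_+-P_-)^2+(X_+-X_-)\,y^2\sinh2\omega-(1-\kappa)Y(y^2-1).
\end{equation}
\end{proposition}

\begin{proof}
Let $\beta_\pm:=e^{h\pm\hat\chi}=g_\pm/\hat\sigma$. Expanding the square in \eqref{J} gives
\[
J_\pm=y^2e^{\pm2\omega}+\kappa y^2+1-\kappa-2y^{1+\kappa}e^{\pm\omega}.
\]
Since $y^2=\sigma/\hat\sigma$ and $y^{1+\kappa}=S/\widehat S$, it follows that
\[
g_\pm J_\pm=\beta_\mp\sigma e^{\pm2\chi}+\kappa\beta_\pm\sigma+(1-\kappa)g_\pm-2Se^{\pm\chi}.
\]
We multiply the equations \eqref{null} by $\beta_\mp$, add them, and use \eqref{entropy}. Only the smooth multipliers are differentiated, and we obtain
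\[
\begin{aligned}
\sum_\pm L_\pm(g_\pm J_\pm)
&\le\sigma\sum_\pm\Big(e^{\pm2\chi}L_\pm\beta_\mp+\kappa L_\pm\beta_\pm\mp(1+\kappa)\Phi'\beta_\pm\Big)+(1-\kappa)Y\\
&=y^2\sum_\pm\Big(X_\pm e^{\pm2\omega}+g_\pm\big(\kappa L_\pm(h\pm\hat\chi)-(1+\kappa)L_\pm\Phi\big)\Big)+(1-\kappa)Y .
\end{aligned}
\]
The definition of $S$ gives $\Phi=h+k^2\ln\widehat S$. As $k^2(1+\kappa)=1-\kappa$, we have
\[
\kappa(h\pm\hat\chi)-(1+\kappa)\Phi=-(h\mp\hat\chi)-(1-\kappa)\ln g_\pm .
\]
The right-hand side above is therefore equal to
\[
y^2\sum_\pm X_\pm\big(e^{\pm2\omega}-1\big)-(1-\kappa)Y(y^2-1).
\]
This is the right-hand side of \eqref{rel-eq}, because $e^{\pm2\omega}-1=2\sinh^2\omega\pm\sinh2\omega$ and $P_+-P_-=2y\sinh\omega$.
\end{proof}

We now choose the Michel flow as the comparison flow. Here $e^{\pm\bar\chi}=(1\mp w)/\sqrt{1-w^2}$, while \eqref{fluxes} gives $\bar\sigma=\mu_*(1-w^2)/w$ and $\bar S=\mu_*\sqrt{1-w^2}/w$. Consequently,
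\begin{equation}\label{multipliers}
g_\pm=\mu_*\frac{1\mp w}w,\qquad e^{h\mp\bar\chi}=\frac1{1\mp w},\qquad X_+=X_-=\mu_*\frac{w'}w,\qquad Y=0 .
\end{equation}
Define the {\bf relative entropy} and its {\bf flux} by
\[
\eta:=\frac{1-w}wJ_++\frac{1+w}wJ_-,\qquad \psi:=\frac{1-w}wJ_+-\frac{1+w}wJ_- .
\]
Then $|\psi|\le\eta$, and \eqref{rel-eq} reduces to
\begin{equation}\label{basic}
\del_t\eta+\del_x\psi\le\frac{w'}w\,(P_+-P_-)^2\le0 .
\end{equation}
By \eqref{w}, we have $\overline W_0\simeq1$ and $\overline W_\pm\simeq N^{\pm1}$. Lemma~\ref{equiv} thus yields
\begin{equation}\label{eta-d}
d^2\simeq N^2J_++J_-,\qquad \eta\simeq r^2d^2 .
\end{equation}

\subsection*{The monotonicity formula}

The right-hand side of \eqref{basic} vanishes whenever $v=\bar v$, whatever the density. Moreover, $\int\eta\,dx$ diverges at the horizon for typical data. Both defects are removed by a weight depending on
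\[
s:=1-w^2\simeq N^2 .
\]
A function $\varphi:[0,1]\to[0,\infty)$ is called an {\bf admissible weight} if it is Lipschitz continuous, nondecreasing and concave. Its derivative $\dot\varphi$ then satisfies $\dot\varphi\ge0$ and $\varphi-s\dot\varphi\ge0$. We set
\[
\Hcal_\varphi(t):=\int_\RR\varphi(s)\,\eta(t,x)\,dx,\qquad Q:=(1-w)P_+-(1+w)P_-,
\]
and
\begin{equation}\label{B}
\Bcal_\varphi:=\dot\varphi(s)\big(4w^2G(y)+Q^2\big)+\big(\varphi(s)-s\dot\varphi(s)\big)(P_+-P_-)^2\ge0 .
\end{equation}

\begin{theorem}[Monotonicity formula]\label{mono}
For every entropy solution and every admissible weight,
\begin{equation}\label{mono-local}
\del_t\big(\varphi(s)\eta\big)+\del_x\big(\varphi(s)\psi\big)+\frac{|w'|}w\,\Bcal_\varphi\le0 .
\end{equation}
Furthermore, for all $0\le t_1<t_2$,
\begin{equation}\label{mono-global}
\Hcal_\varphi(t_2)+\int_{t_1}^{t_2}\!\!\int_\RR\frac{|w'|}w\,\Bcal_\varphi\,dxdt\le\Hcal_\varphi(t_1).
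\end{equation}
\end{theorem}

\begin{proof}
We multiply \eqref{basic} by $\varphi(s)$. Since $s'=-2ww'$, we find
\[
\del_t(\varphi\eta)+\del_x(\varphi\psi)\le\frac{w'}w\Big(2w\dot\varphi\,\big((1+w)J_--(1-w)J_+\big)+\varphi\,(P_+-P_-)^2\Big).
\]
Here $(1+w)J_--(1-w)J_+=2wG+(1+w)P_-^2-(1-w)P_+^2$. Comparing coefficients, we check the key identity
\[
2w\big((1+w)P_-^2-(1-w)P_+^2\big)+(1-w^2)(P_+-P_-)^2=Q^2 .
\]
It shows that the large bracket equals $\Bcal_\varphi$, which proves \eqref{mono-local}.

Next, we apply \eqref{integrated} with the cutoff $\theta_\Lambda$. The terms containing derivatives of $\theta_\Lambda$ are nonpositive, since $|\psi|\le\eta$. Letting $\Lambda\to\infty$, we obtain \eqref{mono-global} by monotone convergence. No information on the solution at the horizon or at infinity is needed.
\end{proof}

\begin{lemma}[A coercive weight]\label{coercive}
The weight $\varphi_0(s):=3s-s^2$ is admissible, and
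\[
\Hcal_{\varphi_0}\simeq\Ecal,\qquad \frac{|w'|}w\,\Bcal_{\varphi_0}\,dx\gtrsim\frac{N^2}{r^5}\,d^2\,dr .
\]
\end{lemma}

\begin{proof}
The first relation follows from \eqref{eta-d}, since $\varphi_0(s)\,dx\simeq dr$. For the second one, write $D:=(1-w)(P_+-P_-)$. As $\dot\varphi_0\ge1$ and $\varphi_0-s\dot\varphi_0=s^2\ge(1-w)^2$, we have
\[
\Bcal_{\varphi_0}\ge4w^2G+Q^2+D^2 .
\]
Now $2wP_-=D-Q$, so $w^2J_-\le\frac12\Bcal_{\varphi_0}$. Also $(1-w)P_+=D+(1-w)P_-$, so
\[
w^2(1-w)^2J_+\le2D^2+2w^2J_-\le3\Bcal_{\varphi_0}.
\]
By \eqref{w} and \eqref{eta-d}, it follows that $\Bcal_{\varphi_0}\gtrsim w^2(J_-+N^4J_+)\gtrsim w^2N^2d^2$. Finally, $w|w'|\,dx\simeq r^{-5}dr$.
\end{proof}

\section{The initial value problem}\label{sec:5}

\subsection*{Existence of entropy solutions}

Global weak solutions with large data are provided by \cite[Theorem 8.1]{LX}. That statement does not include the entropy inequality, so we go through the construction, which is standard. It is not used in the proof of the main theorem.

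\begin{proposition}[Global existence]\label{existence}
If $\ln\rho_0$ and $\chi_0$ have locally bounded variation in $(2M,\infty)$, then there exists a global entropy solution with these data. The functions $\ln\rho$ and $\chi$ are locally bounded, have locally bounded variation, and are continuous in time with values in $L^1_{\rm loc}$. In particular, all times are regular.
\end{proposition}

\begin{proof}
{\bf Step 1. The homogeneous system.} Let $V:=(\ln\sigma,\chi)$. Without its source, \eqref{balance} is the system studied by Smoller and Temple \cite{ST}, following Nishida \cite{Nishida}. We use the following results from \cite{ST} (see also \cite[Section 6]{LX}).
\begin{itemize}
\item For any states $V_L,V_R$, the Riemann problem is solved by two waves with speeds in $(-1,1)$, each being a Lax shock or a rarefaction.
\item The total variation $\Sigma(V_L,V_R)$ of $\ln\sigma$ in this solution depends on $V_R-V_L$ only, and satisfies the triangle inequality.
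\item Let $z$ be the absolute value of the change of $\ln\sigma$ across a wave, and let $c:=k/(1+k^2)$. The change of $\chi$ has absolute value $cz$ for a rarefaction and $\operatorname{arsinh}(2c\sinh(z/2))$ for a shock. The two changes have opposite signs in the first family and the same sign in the second.
\end{itemize}
The change of $\chi$ thus lies between $cz$ and $z/2$ in absolute value. In a Riemann solution, either the two changes of $\ln\sigma$ have the same sign, or the two changes of $\chi$ do. Hence $\Sigma(V_L,V_R)\simeq|V_R-V_L|$ for all states.

{\bf Step 2. The source.} Without its fluxes, \eqref{balance} becomes
\begin{equation}\label{source}
\del_tV=\frac{(1+\kappa)\Phi'}{1+\kappa\cosh2\chi}\Big(-\sinh2\chi,\ \frac{\cosh2\chi+\kappa}2\Big).
\end{equation}
The right-hand side is bounded and globally Lipschitz continuous in $(x,\chi)$. Along \eqref{source}, one has $\del_t(S\cosh\chi)=-(1+k^2)^{-1}\Phi'S\sinh\chi$. This cancels the derivative of the entropy flux $S\sinh\chi$ with respect to its explicit dependence on $x$. Thus \eqref{entropy} is the usual entropy inequality for the balance law \eqref{balance}.

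{\bf Step 3. The scheme.} On a mesh with $\Delta x=2\Delta t$, we alternate a step of Glimm's scheme \cite{Glimm} for the homogeneous system with a step of \eqref{source}, in which $x$ is frozen at the center of each cell. By the triangle inequality, the first step does not increase the sum of the strengths $\Sigma(V_j,V_{j+1})$ of neighboring cell values over a numerical domain of dependence. The second step adds to $V_j$ an increment $I_j=O(\Delta t)$ with $|I_{j+1}-I_j|\lesssim\Delta t\,(|V_{j+1}-V_j|+\Delta x)$. By Step 1,
\[
\Sigma(V_j+I_j,V_{j+1}+I_{j+1})\le\Sigma(V_j,V_{j+1})+C|I_{j+1}-I_j|\le(1+C\Delta t)\,\Sigma(V_j,V_{j+1})+C\Delta t\Delta x .
\]
The total variation of $V$ is therefore bounded on compact sets, uniformly in the mesh. The usual $L^1_{\rm loc}$ Lipschitz estimate in time follows, and with it a local sup-norm bound.

By Helly's theorem and the consistency of the random choice method (\cite{Glimm,DH} and \cite[Chapter 13]{DafBook}), a subsequence converges to a weak solution for a suitable sampling sequence. The limit satisfies each entropy inequality that holds for the Riemann solutions. By Lemma~\ref{shock} and Step 2, it satisfies \eqref{entropy}.
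\end{proof}

\subsection*{Convergence to the Michel flow}

We can now state our main result. It applies to all entropy solutions, so that uniqueness plays no role.

\begin{theorem}[The Michel flow is a global attractor]\label{main}
Let $k\in(0,1)$, $M>0$ and $\rho_\infty>0$. Consider initial data of arbitrary size with $\Ecal(0)<\infty$, that is, satisfying \eqref{H} and \eqref{F} with $b=b_*$. Then every entropy solution of \eqref{Euler} with these data has the following properties.
\begin{enumerate}
\item {\bf Stability and integrated decay.} With a constant $C$ depending on $k$ and $M$ only,
\begin{equation}\label{main-est}
\sup_{t\ge0}\Ecal(t)+\int_0^\infty\!\!\int_{2M}^\infty\frac{N^2}{r^5}\,d(t,r)^2\,drdt\le C\,\Ecal(0).
\end{equation}
\item {\bf Convergence up to the horizon.} For every $R>2M$,
\[
\lim_{t\to\infty}\int_{2M}^Rd(t,r)^2\,dr=0 .
\]
\item {\bf Selection of the accretion rate.} For every $R>2M$, as $t\to\infty$, one has $\rho(t,\cdot)\to\bar\rho$ and
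\[
\Mdot(t,\cdot)\longrightarrow\Mdot_*=\pi M^2\rho_\infty\,\frac{1+k^2}{k^3}\,(1+3k^2)^{\frac{1+3k^2}{2k^2}}\qquad\text{in }L^1(2M,R).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
{\bf Step 1. The estimate.} Theorem~\ref{mono} with $\varphi=\varphi_0$ and $t_1=0$, together with Lemma~\ref{coercive}, gives \eqref{main-est}. Both sides are homogeneous of degree one in the density, so $C$ does not depend on $\rho_\infty$.

{\bf Step 2. Convergence away from the horizon.} Fix $A>0$ and $t>1$. We apply \eqref{integrated} to \eqref{basic} between a time $t_1\in(t-1,t)$ and $t$, using the cutoff $\theta_\Lambda$ with $\Lambda=A+1+t$. This gives
\[
\int_{|x|\le A}\eta(t,x)\,dx\le\int_{|x|\le A+2}\eta(t_1,x)\,dx .
\]
Averaging in $t_1$, we obtain
\[
\int_{|x|\le A}\eta(t,x)\,dx\le\int_{t-1}^\infty\int_{|x|\le A+2}\eta\,dxdt_1 .
\]
By \eqref{eta-d} and \eqref{main-est}, the right-hand side is the tail of a convergent integral, and so tends to $0$ as $t\to\infty$.

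{\bf Step 3. No concentration at the horizon.} For $\delta\in(0,1)$, the weight $\varphi_\delta(s):=\min(s,\delta)$ is admissible, and $\{s\le\delta\}$ is an interval of the form $(2M,r_\delta]$. By \eqref{eta-d} and Theorem~\ref{mono}, for all $t$,
\[
\int_{2M}^{r_\delta}d(t,r)^2\,r^2dr\lesssim\int_{\{s\le\delta\}}s\,\eta(t,x)\,dx\le\Hcal_{\varphi_\delta}(t)\le\int_\RR\min(s,\delta)\,\eta(0,x)\,dx .
\]
Since $\int s\,\eta(0,x)\,dx\simeq\Ecal(0)<\infty$, the last term tends to $0$ with $\delta$ by dominated convergence. Combined with Step 2, this proves the second statement.

{\bf Step 4. The accretion rate.} We have $\rho=W_0^2$ and $\Mdot=\pi(1+k^2)r^2N^2(W_-^2-W_+^2)$. As $|\overline W|_r\lesssim1$,
\begin{equation}\label{rate}
|\rho-\bar\rho|+r^{-2}|\Mdot-\Mdot_*|\lesssim d+d^2 .
\end{equation}
The third statement thus follows from the second one.
\end{proof}

\subsection*{The other equilibria}

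Among the equilibria of \cite{LX} with the same state at infinity as the Michel flow, one finds the static atmosphere, the subsonic flows, and flows with a standing shock. The next result shows that they owe their existence to singular data at the horizon.

\begin{corollary}[Instability of the other equilibria]
\begin{enumerate}
\item The Michel flow is the only steady or time-periodic entropy solution with $\Ecal(0)<\infty$.
\item Consider a piecewise smooth equilibrium with finitely many shocks, such that $\rho\to\rho_\infty$ and $v\to0$ at infinity. Given any $\delta>0$, replace its density and velocity by constants on $(2M,2M+\delta)$. Then every entropy solution with these data converges to the Michel flow, in the sense of Theorem~\ref{main}.
\end{enumerate}
\end{corollary}

\begin{proof}
For a time-periodic solution, the spacetime integral in \eqref{main-est} is finite only if $d\equiv0$. In the second statement, the modified data satisfy \eqref{H}. For large $r$, \eqref{steady-eq} gives $v=O(r^{-2})$ and $\sqrt{\rho/\rho_\infty}=1+b_*/r+O(r^{-2})$. Hence \eqref{F} holds with $b=b_*$.
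\end{proof}

\begin{proposition}[Sharpness of the horizon condition]
There is a steady entropy solution with $v>0$ which satisfies \eqref{F} with $b=b_*$, and for which the integrand in \eqref{H} is comparable to $1/(r-2M)$.
\end{proposition}

\begin{proof}
Fix $v_R\in(k^2,k)$ and let $v_L:=k^2/v_R\in(k,1)$. For $r>r_*$, let $v\in(0,k)$ solve $f(v)e^\Phi=f(v_R)e^{\Phi(r_*)}$. For $r<r_*$, let $v\in(k,1)$ solve $f(v)e^\Phi=f(v_L)e^{\Phi(r_*)}$. Choose $\rho$ so that $\sigma v/(1-v^2)$ is the same constant on both sides, and so that $\rho\to\rho_\infty$ at infinity. By Lemmas~\ref{shock} and~\ref{steady}, this is an entropy solution with a Lax shock at $r_*$, and it satisfies the far-field condition as in the previous proof. At the horizon, $v\to1$, and $\Theta$ has a positive limit by \eqref{steady-eq}. Hence $\rho$ has a positive limit and $1-v$ is comparable to $r-2M$.
\end{proof}

\section{Accretion of an initially homogeneous gas}\label{sec:6}

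The most natural initial value problem in accretion theory is
\begin{equation}\label{homogeneous}
\rho_0\equiv\rho_\infty,\qquad v_0\equiv0 .
\end{equation}
These data satisfy \eqref{H}, and \eqref{F} with $b=0\ne b_*$, so that $\Ecal(0)=\infty$. The missing tail $(b_*-b)/r$ is built up by an acoustic front which travels to infinity. We include this front in the comparison flow.

\begin{theorem}[Data with infinite relative entropy]\label{slow}
Consider initial data of arbitrary size satisfying \eqref{H} and \eqref{F} for some $b\in\RR$, for instance \eqref{homogeneous}. Then, for every entropy solution, all $2M<R_1<R$ and all $T\ge2$,
\[
\frac1T\int_0^T\!\!\int_{2M}^RN^2d^2\,drdt\le C\,\frac{\ln T}T,\qquad
\frac1T\int_0^T\!\!\int_{R_1}^R|\Mdot-\Mdot_*|\,drdt\le C\Big(\frac{\ln T}T\Big)^{1/2},
\]
where $C$ depends on $k$, $M$, $R_1$, $R$ and the data, but not on $T$.
\end{theorem}

\begin{proof}
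In this proof, constants may depend on the data. They never depend on $T$ or on the parameter $\ell\ge\ell_0:=\max(R,3M,1)$, which is chosen in Step 4.

{\bf Step 1. The comparison flow.} Let $\zeta$ be a smooth function equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. We set
\[
F(z):=(1+\kappa)(b-b_*)\,z\,\zeta(z/\ell),\qquad \xi:=\frac{\dot F(r-kt)}r,\qquad \tau:=k\,\del_r\Big(\frac{F(r-kt)}r\Big),
\]
where $\dot F=dF/dz$. The pair $(\xi,\tau)$ is an outgoing solution of the equations of linear acoustics,
\begin{equation}\label{acoustic}
\del_t\xi+\del_r\tau+\frac2r\tau=0,\qquad \del_t\tau+k^2\del_r\xi=0 .
\end{equation}
It is supported in $\Omega:=\{r\ge kt+\ell\}$. In this region,
\begin{equation}\label{bounds}
|\xi|+|\tau|\lesssim\frac1r,\qquad |\del_{t,r}\xi|+|\del_{t,r}\tau|\lesssim\eps:=\frac1{r^2}+\frac1{r\ell}\mathbf 1_{\{r\le kt+2\ell\}} .
\end{equation}
With $\lambda(t):=1/\big(\ell(kt+\ell)\big)$, we have
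\begin{equation}\label{eps}
\eps\le2\lambda\quad\text{in }\Omega,\qquad \int_{kt+\ell}^\infty\eps^2\,dr\le3\ell\lambda^2 .
\end{equation}
We apply Proposition~\ref{rel} to the comparison flow
\[
\hat\rho:=\bar\rho\,e^{(1+k^2)\xi},\qquad \hat\chi:=\bar\chi+\tau,
\]
and write $\hat\eta:=(g_+J_++g_-J_-)/\mu_*$ and $\hat\psi:=(g_+J_+-g_-J_-)/\mu_*$. Outside $\Omega$, the comparison flow is the Michel flow. Inside $\Omega$, we have $\hat\eta\simeq r^2(J_++J_-)$.

{\bf Step 2. The residual.} We have $\widehat S=\bar Se^\xi$, and $h$ differs from its Michel value by $-k^2\xi$. Hence \eqref{multipliers} gives $g_\pm=\mu_*w^{-1}(1\mp w)e^{\xi\pm\tau}$ and
\[
\begin{aligned}
\frac w{\mu_*}X_\pm&=e^{\xi\pm\tau}\Big(w'-(1\mp w)L_\pm(k^2\xi\pm\tau)\Big),\\
\frac w{\mu_*}Y&=\sum_\pm e^{\xi\pm\tau}\Big(\mp\frac{w'}w+(1\mp w)L_\pm(\xi\pm\tau)\Big).
\end{aligned}
\]
In $\Omega$, each of the factors $e^{\xi\pm\tau}$, $1\mp w$ and $N^2$ equals $1+O(1/r)$. Using \eqref{w}, \eqref{w-far} and \eqref{bounds}, we find
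\[
\begin{aligned}
\frac w{\mu_*}(X_+-X_-)&=-2\big(\del_t\tau+k^2\del_r\xi\big)+O(\eps/r),\\
\frac w{\mu_*}Y&=2\Big(\del_t\xi+\del_r\tau+\frac2r\tau\Big)+O(\eps/r).
\end{aligned}
\]
The leading terms vanish by \eqref{acoustic}. Therefore
\[
|X_\pm|\lesssim r^2\eps,\qquad |X_+-X_-|+|Y|\lesssim r\eps .
\]
By Lemma~\ref{equiv}, with $J:=J_++J_-$, we have $(P_+-P_-)^2\lesssim J$ and $|y^2\sinh2\omega|+|y^2-1|\lesssim\sqrt J+J$. In $\Omega$, the right-hand side of \eqref{rel-eq} is thus bounded by
\[
C\eps\big(\hat\eta+\sqrt{\hat\eta}\big)\lesssim\lambda\hat\eta+\eps^2/\lambda .
\]
We now multiply \eqref{rel-eq} by $a:=\varphi_0(s)$. In $\Omega$, we have $a\simeq1$ and $|a'\hat\psi|\lesssim r^{-5}\hat\eta\lesssim\lambda\hat\eta$. Outside $\Omega$, the pointwise computation leading to \eqref{mono-local} is unchanged. Altogether,
\begin{equation}\label{slow-local}
\del_t(a\hat\eta)+\del_x(a\hat\psi)+\mathbf 1_{\Omega^c}\frac{|w'|}w\,\Bcal_{\varphi_0}\le C\,\mathbf 1_\Omega\big(\lambda a\hat\eta+\eps^2/\lambda\big).
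\end{equation}

{\bf Step 3. The initial relative entropy.} At $t=0$ and for $r\ge2\ell$, we have $\tau=0$ and $\frac{1+k^2}2\xi=(b-b_*)/r$. Hence, for $r\ge3M$,
\[
\widehat W(0,r)=\Big(1+\frac br\Big)(1,1,1)+O(r^{-2})+O(r^{-1})\mathbf 1_{\{r\le2\ell\}},
\]
while $\widehat W=\overline W$ for $r\le3M$. Lemmas~\ref{finite} and~\ref{equiv}, together with \eqref{H}, then give
\[
\int_\RR a\hat\eta(0,x)\,dx\lesssim\int_{2M}^\infty|W(0,r)-\widehat W(0,r)|_r^2\,r^2dr\lesssim\ell .
\]

{\bf Step 4. Conclusion.} The functions
\[
e_\Lambda(t):=\ell+\int_\RR\theta_\Lambda a\hat\eta\,dx,\qquad
D_\Lambda(t):=\int_0^t\!\!\int_{\{r<R\}}\theta_\Lambda\frac{|w'|}w\,\Bcal_{\varphi_0}\,dxdt_1
\]
are locally integrable in $t$, and $\{r<R\}\subset\Omega^c$. We test \eqref{slow-local} with $\theta_\Lambda$ and use $|\hat\psi|\le\hat\eta$, \eqref{eps}, Step 3, and the fact that $dx\le3\,dr$ in $\Omega$. This yields
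\[
e_\Lambda(t)+D_\Lambda(t)\le C\ell+C\int_0^t\lambda\,e_\Lambda\,dt_1 .
\]
By Gronwall's lemma,
\[
D_\Lambda(T)\le C\ell\exp\Big(C\int_0^T\lambda\,dt\Big)=C\ell\exp\Big(\frac C{k\ell}\ln\Big(1+\frac{kT}\ell\Big)\Big).
\]
We choose $\ell:=\ell_0+\ln T$, so that the exponential is bounded independently of $T$. Letting $\Lambda\to\infty$ and using Lemma~\ref{coercive}, we obtain the first estimate. The second one follows from \eqref{rate} and the Cauchy--Schwarz inequality.
\end{proof}

\section{Remarks on related models}\label{sec:7}

\subsection*{Other static black holes}

For a metric of the form \eqref{metric} with another function $N(r)$, and with $dx=dr/N^2$, the fluid again satisfies \eqref{null} and \eqref{entropy}, with the same formula for $\Phi$. Suppose that $x$ ranges over $\RR$, that $\Phi\to+\infty$ at both ends, and that $\Phi$ has a single critical point, which is nondegenerate. The proof of Proposition~\ref{Michel} then produces a transonic flow with $w'<0$. Theorem~\ref{mono} relies only on this sign and on \eqref{fluxes}, so it remains true. As in Lemma~\ref{coercive} and in Step 2 of the proof of Theorem~\ref{main}, every entropy solution with $\Hcal_{\varphi_0}(0)<\infty$ converges to the transonic flow on compact subsets of the exterior region.

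This covers all Reissner--Nordstr\"om black holes, $N^2=1-2M/r+q^2/r^2$ with $|q|\le M$. Indeed, in this case
\[
r^3\Phi'=2k^2(r^2-2Mr+q^2)-(1-k^2)(Mr-q^2)
\]
has exactly one root outside the horizon, and this root is simple.

\subsection*{Limits of the method}

Both structural assumptions of the model are used. For a nonlinear pressure law, the inequality \eqref{basic} acquires a term involving the relative pressure, which has the wrong sign for convex laws. Without spherical symmetry, the tangential velocity contributes a term with the wrong sign at large $r$, reflecting the spin-up of infalling gas. We make no claim in either case. Finally, we obtain decay rates only after integration in time, and for the data \eqref{homogeneous} we prove convergence only in time average.

\end{document}
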